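\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,times,fullpage}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\newtheorem{thm}{Theorem}
\newtheorem{lmm}{Lemma}

\title{From coin-tossing to backing off:\\
every backoff protocol has zero throughput}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Candidates arrive at rate $\lambda$, and in each round those who step
forward play a game that produces a leader with probability $c_n$ when
$n$ take part. If $c_n$ decreases to $c$, the long-run rate of
selections is either $\lambda$ or $c$. We prove that it equals
$\min\{\lambda,c\}$ for every backoff protocol. In particular, every
backoff protocol on the collision channel has zero throughput at every
positive arrival rate, as Aldous proved for binary exponential backoff
in 1987 and predicted in general. Contention windows, age-based
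protocols and Janken games are also treated.
\end{abstract}

\section{Introduction}

A leader is often needed again and again. On a shared channel, for
example, one sender has to be singled out in each time slot while new
senders keep arriving. This is the main use of leader selection by
coin-tossing: it underlies the tree protocol of Capetanakis \cite{Ca}
and Tsybakov and Mikhailov \cite{TsMi}, which serves everybody when the
arrival rate is small enough. For a fixed group of $n$ candidates,
Fuchs, Hwang and Itoh \cite{FHI} showed that the efficiency of such
games is decided by \emph{ties}. A generalized rock-paper-scissors
(Janken) game lasts a logarithmic number of rounds if a large crowd
rarely ties, and an exponential number otherwise. We study what ties do
when the candidates form a stream.

The tree protocol controls the size of the crowd by having the
candidates follow the outcome of every round. The usual alternative,
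used in Ethernet and in cloud services, is to \emph{back off}. A
\emph{backoff protocol} is a sequence $p_0,p_1,\ldots$ in $(0,1]$, and
a candidate who has failed $k$ times steps forward with probability
$p_k$ in each round. On the \emph{collision channel}, a round selects a
leader, who then leaves, exactly when one candidate steps forward. Let
the arrivals be Poisson of rate $\lambda>0$, and let $S_t$ be the
number of leaders selected in the first $t$ rounds. The limit of
$S_t/t$ is the \emph{throughput}.

Kelly and MacPhee \cite{Ke,KM} proved that $S_t$ stays bounded when
$1/p_k$ grows subexponentially. For $p_k=2^{-k}$, Aldous \cite{Al}
proved that
\begin{equation}\label{zero}
    S_t/t\longrightarrow0\qquad\text{almost surely, for every }\lambda>0,
\end{equation}
and he expected his argument to extend to all backoff protocols. Later
work concentrated on a weaker form of this prediction, that the
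underlying Markov chain is not positive recurrent. Goldberg, Jerrum,
Kannan and Paterson \cite{GJKP} proved it for $\lambda\ge0.42$.
Goldberg and Lapinskas proved it for all $\lambda$, first outside a
special class of sequences \cite{GL1}, and recently, by a long and
intricate argument, for all sequences \cite{GL2}.

Results of this kind do not determine the throughput. When $p_k$ decays
very fast, say $p_k=2^{-2^k}$, positive recurrence fails simply because
the mean waiting time is infinite. That is compatible with
$S_t\sim\lambda t$; see Section~\ref{app}. To our knowledge, it was not
known whether such a protocol can serve almost all of its candidates.

We prove \eqref{zero} for all backoff protocols, and for general games.
Suppose that a round with $n$ participants selects one of them,
uniformly at random, with probability $c_n$, and is a tie otherwise.
The collision channel has $c_1=1$ and $c_n=0$ for $n\ge2$. For constant
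$p_k$, that is, without any backing off, Ghez, Verd\'u and Schwartz
\cite{GVS} showed that the critical arrival rate is $\lim c_n$. It
turns out that no backoff protocol does better.

\begin{thm}[Backoff protocols]\label{main}
For every backoff protocol, every game $(c_n)$ and every $\lambda>0$,
\[
    \limsup_{t\to\infty}\frac{S_t}{t}\le c:=\limsup_{n\to\infty}c_n
    \qquad\text{almost surely}.
\]
If $(c_n)$ is nonincreasing, then $S_t/t\to\min\{\lambda,c\}$ almost
surely. In particular, \eqref{zero} holds for every backoff protocol on
the collision channel.
\end{thm}

This contains the theorem of \cite{GL2}, which we do not use. The
method also covers contention windows, many protocols with memory, and
all monotone age-based protocols.

The arguments of \cite{Al,GL1} follow a single jam that deepens forever,
and this is not available when $p_k$ decays very fast. We argue instead
by downward induction on an artificial noise. With enough added noise,
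the crowd trivially tends to infinity. To remove one unit of noise, we
let the candidates of age less than $T$ supply it. Gathering enough of
them has probability $e^{-o(T)}$, whereas by the induction hypothesis
losing them again takes a time $e^{\Omega(T)}$. So they are eventually
present with high probability, and this forces the crowd to tend to
infinity without that unit. Comparing two such time scales is a standard
idea in the study of metastability. The induction is what makes it
usable for an arbitrary sequence $(p_k)$.

Section~\ref{dich} defines the model and proves the general theorems.
Section~\ref{app} deduces Theorem~\ref{main} and treats other examples.
Section~\ref{ext} deals with retry limits and mixed populations. We end
with a remark on the protocols that remain out of reach.

\section{Dichotomous behavior of the throughput}\label{dich}

We first show that, for a nonincreasing game, the throughput can take
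only two values. We then give two conditions under which it is the
value of an infinite crowd.

\subsection{Games and protocols}

In each round $t=1,2,\ldots$, an independent Poisson$(\lambda)$ number
of candidates arrive. A candidate arriving in round $s$ has \emph{age}
$a$ in round $s+a$. It carries an independent copy of an infinite random
set $A\subseteq\{0,1,\ldots\}$, its \emph{schedule}, and makes an
\emph{attempt} at each age in $A$ until it is selected. The law of $A$
is the \emph{protocol}. This describes all acknowledgement-based
protocols in which candidates never give up. We write $N_t$ for the
number of attempts in round $t$. The \emph{game} is any sequence
$c_n\in[0,1]$, with $c_0=0$, and $c:=\limsup c_n$.

The \emph{hazard} of a candidate at age $a$ is the random variable
\[
    h_a:=\P\bigl(a\in A\mid A\cap[0,a)\bigr).
\]
It is a function of the schedule, so it is defined even after the
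candidate has left. Our index for a protocol is its \emph{spread}
\begin{equation}\label{kappa}
    \kappa:=\sup_{\gamma>0}\ \limsup_{T\to\infty}\
    \frac1T\sum_{0\le a<T}\P\Bigl(h_a\ge\frac{\gamma}{T}\Bigr)\in[0,1].
\end{equation}
We will see that $\kappa=1$ for every backoff protocol.

\paragraph{Thresholds.}
Give each candidate an independent uniform \emph{priority} for each age.
A \emph{system} consists of candidates, with arrival rounds, priorities
and possibly finite schedules, together with \emph{thresholds}
$r_t\in\mathbb{Z}\cup\{\infty\}$. Only finitely many candidates arrive
up to any given round. Round $t$ is \emph{open} if $N_t\le r_t$. A
candidate may leave only in an open round in which it has the highest
priority among those attempting. The system is \emph{generous} if such a
candidate always leaves.

Let $V_t$ be independent and uniform on $[0,1]$, and put
\[
    R_t:=\sup\{n\ge1:V_t<c_n\}\qquad(\sup\emptyset:=0),
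\]
so that $\P(R_t=\infty)=c$. We realize the actual process by selecting
the participant of highest priority when $V_t<c_{N_t}$. It is then a
system with thresholds $R_t$, and it is generous if $(c_n)_{n\ge1}$ is
nonincreasing.

\begin{lmm}[Comparison]\label{comp}
Let $\Sigma$ be a generous system that starts empty and runs on an
interval $J$ of rounds, with thresholds $r_t$. Let $\Sigma'$ be any
system, with thresholds $r'_t$, that contains the candidates of $\Sigma$
with the same arrival rounds and priorities. Assume that their schedules
in $\Sigma$ are initial segments of those in $\Sigma'$. Let $e_t$ be the
number of attempts made in round $t$ in $\Sigma'$ that are not scheduled
in $\Sigma$. If
\[
    r'_t-e_t\le r_t\qquad(t\in J),
\]
then every attempt made in $\Sigma$ is made in $\Sigma'$, and every
round of $J$ that is open in $\Sigma'$ is open in $\Sigma$.
\end{lmm}
\begin{proof}
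Assume both claims for the rounds before $t$, and consider a candidate
attempting in round $t$ in $\Sigma$. Suppose it left $\Sigma'$ in a
round $s<t$. Then it attempted in round $s$ in $\Sigma$ as well. That
round was open in $\Sigma$, and its competitors there were among its
competitors in $\Sigma'$. So it left $\Sigma$ in round $s$, a
contradiction. This proves the first claim for round $t$. It gives
$N'_t\ge N_t+e_t$, and the second claim follows.
\end{proof}

\subsection{Saturation and the gap}

For a random variable $r$, let $\Sigma(r)$ be the generous system with
our Poisson arrivals and with thresholds that are independent copies of
$r$, independent of the candidates. We say that $r$ \emph{saturates} if
$N_t\to\infty$ in probability in $\Sigma(r)$.

\begin{lmm}\label{sat}
\textup{(i)} If $r$ does not saturate, then $S_t/t\to\lambda$ almost
surely in $\Sigma(r)$.

\textup{(ii)} Let $\delta>0$. Suppose that for infinitely many $T$ there
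is a round at whose start $\Sigma(r)$ contains on average at least
$\delta T$ candidates of age at most $T$. Then $r$ saturates.

\textup{(iii)} If $\P(r\ge1)<\lambda$, then $r$ saturates.
\end{lmm}
\begin{proof}
Let $\omega_t$, $t\in\mathbb{Z}$, be independent copies of the data of
one round: its threshold, and its list of arrivals with their schedules
and priorities. Let $\Sigma^s$ be the generous system of the candidates
arriving in rounds $s,s+1,\ldots$. By Lemma~\ref{comp}, the set of
attempts made grows as $s$ decreases. Since schedules are infinite, so
does the set of candidates present at a given time. Let $N^*$ be the
limit, as $s\to-\infty$, of the number of attempts in round $0$. By
stationarity, $r$ saturates if $N^*=\infty$ almost surely.

Say that a candidate \emph{reaches age $a$} if, in some $\Sigma^s$, it
has not left before that age. Call it \emph{persistent} if it reaches
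every age. Let $b(a)$ be the mean number of arrivals of one round that
reach age $a$. It decreases to the mean number $b$ of persistent ones.

We claim that $b>0$ implies $N^*=\infty$. Let $I_t$ be the set of
persistent arrivals of round $t$. Given $\varepsilon>0$, choose $n$ and
a set $I'_0$ of arrivals of round $0$, determined by
$(\omega_t)_{|t|\le n}$, with $\E|I_0\triangle I'_0|\le\varepsilon$.
Define $I'_t$ by shifting. Let $Q_K$ be the number of persistent
candidates for which round $0$ is among the first $K$ scheduled rounds,
and define $Q'_K$ likewise from the sets $I'_t$. Every candidate has
exactly $K$ such rounds, so stationarity gives
\[
    \E Q'_K=K\,\E|I'_0|,\qquad \E|Q_K-Q'_K|\le K\varepsilon .
\]
The contribution of $I'_{-a}$ to $Q'_K$ is bounded by a Poisson variable
of mean $\lambda_a\le\lambda$, where $\sum_a\lambda_a=\lambda K$.
Contributions more than $2n$ rounds apart are independent. Hence
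\[
    \mathbb{V}(Q'_K)\le(4n+1)\sum_a(\lambda_a+\lambda_a^2)
    \le(4n+1)(1+\lambda)\lambda K .
\]
Thus $\limsup_K\E|Q_K/K-b|\le2\varepsilon$ for every $\varepsilon$.
Since $N^*\ge Q_K$ for all $K$, the claim follows.

If $r$ does not saturate, then $b=0$. A candidate present after round
$t$ either arrived in the last $a$ rounds or reaches age $a$. By the
ergodic theorem there are at most $(b(a)+o(1))t$ such candidates, and
letting $a\to\infty$ gives (i). The hypothesis of (ii) gives
$\sum_{a\le T}b(a)\ge\delta T$ infinitely often, so $b\ge\delta$.
Finally, on average at least $(\lambda-\P(r\ge1))T$ candidates remain
after round $T$, so (iii) follows from (ii).
\end{proof}

\paragraph{Cells.}
Given $\ell\ge1$, cut the rounds into \emph{cells} $((i-1)\ell,i\ell]$.
In each cell, run separately the generous system of the candidates
arriving in it, with their schedules cut off at the end of the cell. We
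call this the \emph{cell system}. When the thresholds are independent
copies of $r$, the cells are independent copies of the first $\ell$
rounds of $\Sigma(r)$.

\begin{lmm}\label{conseq}
If $R$ saturates, then in the actual process $N_t\to\infty$ in
probability, and almost surely all limit points of $S_t/t$ lie in
$[\liminf c_n,\limsup c_n]$.
\end{lmm}
\begin{proof}
The first statement follows from Lemma~\ref{comp}. Given $M$ and
$\varepsilon$, choose $\ell$ so that a cell has on average fewer than
$\varepsilon\ell$ rounds with at most $M$ attempts. By Lemma~\ref{comp}
and the law of large numbers, the rounds of the actual process with
$N_t\le M$ have upper density at most $\varepsilon$. They therefore have
density zero. Moreover, $S_t-\sum_{s\le t}c_{N_s}$ is a martingale with
bounded increments, so it is $o(t)$ almost surely.
\end{proof}

Lemmas~\ref{sat}(i) and \ref{conseq} give the following dichotomy.

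\begin{thm}[Gap]\label{gap}
Let $(c_n)_{n\ge1}$ be nonincreasing. For every protocol and every
$\lambda>0$, either $S_t/t\to\lambda$ almost surely, or $S_t/t\to c$
almost surely.
\end{thm}

\subsection{Artificial noise}

From now on in this section, $\lambda>c$. For a constant
$\theta\in(0,1)$ to be chosen, let
\[
    r^{(j)}:=R-\mathrm{Bin}(j,\theta),\qquad
    \Sigma_j:=\Sigma(r^{(j)})\qquad(j\ge0),
\]
where the binomial variable is independent of $R$. Thus $j$ outsiders
each join the crowd with probability $\theta$ in every round. Since
$\P(r^{(j)}\ge1)\to c<\lambda$, Lemma~\ref{sat}(iii) shows that
$r^{(j)}$ saturates for large $j$. To prove that $R=r^{(0)}$ saturates,
it is therefore enough to find \emph{one} $\theta$ such that
\begin{equation}\label{step}
    r^{(j+1)}\text{ saturates}\quad\Longrightarrow\quad
    r^{(j)}\text{ saturates}\qquad\text{for all }j\ge0 .
\end{equation}
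Two estimates are needed. The first says that a surplus of open rounds
is exponentially unlikely under saturation.

\begin{lmm}\label{cells}
Suppose that $r^{(j+1)}$ saturates, and let $\delta>0$. There are $\ell$
and $\beta>0$ such that, for all large $T$ and every interval $J$ of at
most $T$ rounds, the cell system with thresholds $r^{(j+1)}$ satisfies
\[
    \P\bigl(J\text{ has more than }c|J|+\delta T
    \text{ open rounds}\bigr)\le e^{-\beta T}.
\]
\end{lmm}
\begin{proof}
In $\Sigma_{j+1}$, round $t$ is open with probability at most
$\P(N_t\le M)+\P(r^{(j+1)}>M)$, and the last term tends to $c$ as
$M\to\infty$. So for large $\ell$ a cell has on average at most
$(c+\delta/2)\ell$ open rounds. The interval $J$ consists of at most
$|J|/\ell$ whole cells and fewer than $2\ell$ other rounds. Once
$2\ell\le\delta T/4$, Hoeffding's inequality gives the bound with
$\beta=\delta^2/(8\ell)$.
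\end{proof}

The second estimate says that a jam is only subexponentially unlikely,
even without noise. Its proof adapts the externally jammed channel of
\cite{KM,Al}. We use the Harris--FKG inequality in the following form
(see \cite[Theorem~20.4]{LP} for the Poisson part): events that are
increasing in a Poisson process, and decreasing in each of a family of
independent variables independent of that process, are positively
correlated.

\begin{lmm}\label{jam}
Let $\delta>0$. With probability $e^{-o(T)}$ as $T\to\infty$, every
interval $J\subseteq[1,T]$ has at most $c|J|+\delta T$ rounds that are
open in $\Sigma(R)$.
\end{lmm}
\begin{proof}
Choose $M\ge1$ with $\P(R\ge M)<\min\{\lambda,c+\delta/2\}$. Let
$\hat N_t$ count the attempts in the generous system with the same
candidates and thresholds $\hat R_t:=R_t\mathbf{1}_{\{R_t\ge M\}}$. By
Lemma~\ref{sat}(iii), $\P(\hat N_t\ge M)\to1$. Let $a_0$ be the least
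age with $\P(a_0\in A)>0$. There are no attempts in rounds $t\le a_0$,
while $\P(\hat N_t\ge M)>0$ for $t>a_0$, because of first attempts
alone.

By Lemma~\ref{comp}, the events $\{\hat N_t\ge M\}$ are increasing in
the Poisson process of candidates and decreasing in the thresholds.
Hence
\[
    \P\bigl(\hat N_t\ge M\text{ for all }a_0<t\le T\bigr)
    \ge\prod_{a_0<t\le T}\P(\hat N_t\ge M)=e^{-o(T)}.
\]
For $n\ge M$, the conditions $n\le R_t$ and $n\le\hat R_t$ are
equivalent. On the event above, the two systems therefore coincide up to
round $T$, and every open round $t\in(a_0,T]$ has $R_t\ge M$. By
Hoeffding's inequality and a union bound, the probability that some
$J\subseteq[1,T]$ has more than $c|J|+\delta T-a_0$ rounds with
$R_t\ge M$ is exponentially small in $T$. Subtracting it proves the
lemma.
\end{proof}

\subsection{Protocols with positive spread}

\begin{thm}[Positive spread]\label{spread}
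If $\kappa\lambda>c$, then $R$ saturates. Consequently,
$\limsup S_t/t\le c$ almost surely.
\end{thm}

\begin{proof}
By \eqref{kappa}, there are $\gamma,\delta>0$ such that
\begin{equation}\label{scale}
    \lambda\sum_{0\le a<T}\P(h_a\ge\gamma/T)\ge(c+5\delta)T
\end{equation}
for infinitely many $T$. We prove \eqref{step} with
\[
    \theta:=1-e^{-\gamma\delta},
\]
which does not depend on $j$. Assume that $r^{(j+1)}$ saturates, take
$\ell$ and $\beta$ from Lemma~\ref{cells}, and let $T\to\infty$ along
\eqref{scale}. We work in $\Sigma_j$, and call a candidate \emph{old} if
its age is at least $\ell$.

\medskip\noindent\emph{Noise made by old candidates.}
Let $\mathscr{F}_{t}$ be generated by the arrivals and thresholds up to
round $t$, the parts of all schedules and priorities that concern rounds
up to $t$, and auxiliary independent uniform variables
$U_1,\ldots,U_t$. Given $\mathscr{F}_{t-1}$, the candidates who have
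already arrived are scheduled in round $t$ independently, each with
probability equal to its hazard.

Let $E_t$ be the event that some old candidate attempts in round $t$ in
$\Sigma_j$, and let $\pi_t:=\P(E_t\mid\mathscr{F}_{t-1})$. Define
\[
    Z_t:=\begin{cases}
    \mathbf{1}_{E_t}\mathbf{1}_{\{U_t\le\theta/\pi_t\}},
        &\text{if }\pi_t\ge\theta;\\
    \mathbf{1}_{\{U_t\le\theta\}},&\text{if }\pi_t<\theta.
    \end{cases}
\]
Given $\mathscr{F}_{t-1}$, the variable $Z_t$ is Bernoulli$(\theta)$. It
is conditionally independent of $r^{(j)}_t$, of the new arrivals, and of
the attempts and priorities in round $t$ of the candidates who are not
old.

Run the cell system on the same candidates with thresholds
$r^{(j)}_t-Z_t$. No candidate in it is old. So, round by round, it has
the same transition probabilities as the cell system of
Lemma~\ref{cells}, and hence the same law.

\medskip\noindent\emph{Faults.}
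For $t\ge T$, let $Y_t$ be the number of candidates, whether or not they
have left, whose age in round $t$ lies in $[\ell,T)$ and whose hazard in
that round is at least $\gamma/T$. By \eqref{scale}, $Y_t$ is Poisson
with mean at least $(c+4\delta)T$ for large $T$. Call $t$ a \emph{fault}
if
\begin{itemize}
\item $Y_t<(c+3\delta)T$, or
\item some interval $J$ ending at $t-1$, with $|J|<T$, has more than
$c|J|+\delta T$ rounds open in the cell system.
\end{itemize}
After decreasing $\beta$, independently of $T$, each $t\ge T$ is a fault
with probability at most $Te^{-\beta T}$. Put
\[
    n:=\lceil e^{\beta T/2}\rceil,\qquad t_0:=n\ell T+1 .
\]
With probability tending to $1$, there is no fault in $[T,t_0]$.

\medskip\noindent\emph{A jam occurs.}
Consider the $n$ disjoint intervals $(i\ell T-T,i\ell T]$,
$1\le i\le n$. On each of them, run the generous system of its own
arrivals with thresholds $R_t$. These systems are independent, and the
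event of Lemma~\ref{jam} occurs in each with probability $e^{-o(T)}$. So
it occurs in at least one of them with probability tending to $1$. Since
$r^{(j)}_t\le R_t$, Lemma~\ref{comp} then gives a multiple $s$ of
$\ell$, with $T\le s<t_0$, such that
\begin{equation}\label{ign}
    \text{every interval }J\subseteq(s-T,s]\text{ has at most }
    c|J|+\delta T\text{ rounds open in }\Sigma_j .
\end{equation}

\medskip\noindent\emph{The jam persists.}
Assume \eqref{ign}, and that there is no fault in $[T,t_0]$. We show by
induction on $t\in(s,t_0]$ that
\begin{itemize}
\item[(a)] at least $\delta T$ of the candidates counted by $Y_t$ are
present in $\Sigma_j$ at the start of round $t$;
\item[(b)] if round $t$ is open in $\Sigma_j$, then it is open in the
cell system.
\end{itemize}
A candidate counted by $Y_t$ can have left only in an open round of
$(t-T,t)$, and each such round removes at most one candidate. Apply
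\eqref{ign} to the part of this interval up to $s$. To the part after
$s$, apply (b) for the earlier rounds and the fact that $t$ is not a
fault. Altogether there are at most $(c+2\delta)T$ open rounds. As
$Y_t\ge(c+3\delta)T$, this proves (a). It follows that
\[
    \pi_t\ge1-(1-\gamma/T)^{\delta T}\ge\theta ,
\]
so at least $Z_t$ old candidates attempt in round $t$. The same is true
of the earlier rounds of the current cell, which all come after $s$.
Attempts of old candidates are not scheduled in the cell system. Thus
Lemma~\ref{comp} applies with $e_t\ge Z_t$ and gives (b).

By (a) at $t=t_0$, with probability tending to $1$ at least $\delta T$
candidates of age less than $T$ are present at the start of round $t_0$.
Lemma~\ref{sat}(ii) shows that $r^{(j)}$ saturates. This proves
\eqref{step}, and Lemma~\ref{conseq} gives the bound on $S_t$.
\end{proof}

\subsection{Age-based protocols}

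In an \emph{age-based} protocol, the events $\{a\in A\}$ are independent,
with probabilities $q_a$ such that $\sum q_a=\infty$. Instability on the
collision channel for decreasing $q_a$ was shown by Ingenoso \cite{In}.
The spread can vanish here, for instance when $q_a\sim1/(a\log a)$,
because the next attempt may come at any of many time scales. We then
replace the comparison of time scales by a symmetry. The tool is a noisy
majority chain with long memory, similar to the chains of Bramson and
Kalikow \cite{BK}.

\begin{thm}[Age-based protocols]\label{age}
If $(q_a)$ is nonincreasing and $\lambda>c$, then $R$ saturates.
Consequently, the conclusions of Theorem~\ref{main} hold for these
protocols.
\end{thm}

\begin{proof}
If $Tq_T\ge\gamma>0$ infinitely often, then $\kappa=1$ and
Theorem~\ref{spread} applies. So assume that $aq_a\to0$. Choose
$\delta\in(0,1)$ with $(1-\delta)^2\lambda\ge c+4\delta$. We prove
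\eqref{step} with
\[
    \theta:=1-e^{-\eta/2},\qquad\text{where}\quad
    \eta:=\delta e^{-1-\lambda/\delta}.
\]
Assume that $r^{(j+1)}$ saturates, let $T$ be large, and cut the rounds
of $\Sigma_j$ into \emph{blocks} $B_i:=((i-1)T,iT]$.

\medskip\noindent\emph{Messengers.}
Let $g(a):=q_a\prod_{T\le a'<a}(1-q_{a'})$ for $a\ge T$. This is a
nonincreasing probability distribution. Consider a candidate who arrives
in $B_i$ and has age at least $\delta T$ in its last round. For $k\ge2$,
its first scheduled round after $B_i$ is any given round of $B_{i+k}$
with probability at least
$(1-Tq_{\lceil\delta T\rceil})\,g((k+1)T)$. Here
$Tq_{\lceil\delta T\rceil}\to0$, and
\[
    T\sum_{k\ge2}g((k+1)T)\ge\sum_{a\ge3T}g(a)\ge1-2Tq_T\to1 .
\]
So there is a finitely supported probability distribution $\nu$ on
$\{2,3,\ldots\}$ for which this probability is at least
$(1-\delta)\nu(k)/T$.

We can therefore mark each such candidate as a \emph{messenger} with
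probability $1-\delta$, independently of its schedule within $B_i$, with
the following property. The first scheduled round of a messenger after
$B_i$, its \emph{target}, is uniform in $B_{i+k}$, where $k$ has law
$\nu$. Targets are independent of each other and of everything that
happens up to the end of $B_i$. The number $Y_i$ of messengers from
$B_i$ is Poisson, with mean $\mu\in[(c+3\delta)T,\lambda T]$.

\medskip\noindent\emph{Trials.}
A \emph{trial} in $B_i$ is the generous system on $B_i$ of the
candidates arriving there. It is \emph{unfed} if its thresholds are
$r^{(j)}_t$. It is \emph{fed} if they are $r^{(j)}_t-Z_t$, where the
$Z_t$ are independent Bernoulli$(\theta)$ variables, independent of
these candidates and of the $r^{(j)}_t$. Let
$d:=\lfloor(c+\delta)T\rfloor$. The trial \emph{succeeds} if it has at
most $d$ open rounds and $Y_i\ge d+\delta T$.

By Lemmas~\ref{comp} and \ref{cells} and a Poisson tail bound, a fed
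trial fails with probability at most $\varepsilon:=2e^{-\beta T}$, for
some $\beta>0$ independent of $T$. By Lemmas~\ref{comp} and \ref{jam},
an unfed trial succeeds with probability at least
$e^{-o(T)}-e^{-\beta T}$. Fix $T$ so large that this exceeds
$\varepsilon$.

We claim that, given success, $Y_i-d$ stochastically dominates a
Poisson$(\eta T)$ variable $M$. Only the tails at integers $n>\delta T$
need checking. Success is increasing in the marked candidates and
decreasing in the thresholds, so
$\P(Y_i\ge n+d\mid\text{success})\ge\P(Y_i\ge n+d)$. Since $d\le\mu$ and
$\delta T\le\mu\le\lambda n/\delta$, we have
\[
    \frac{\P(Y_i=n+d)}{\P(M=n)}
    \ge e^{-\mu}\Bigl(\frac{\mu}{\eta T}\Bigr)^{n}
    \Bigl(\frac{\mu}{n+d}\Bigr)^{d}
    \ge e^{-\lambda n/\delta}\,e^{(1+\lambda/\delta)n}\,e^{-n}=1 .
\]
Summing over $n$ proves the claim.

\medskip\noindent\emph{The majority chain.}
We define variables $\sigma_i\in\{0,1\}$, and \emph{signals} in later
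blocks, one block at a time. Set $\sigma_i:=0$ for $i\le0$. The
construction will keep the following invariant.
\begin{quote}
Given $\sigma_1,\ldots,\sigma_{i-1}$, the numbers of signals sent from
$B_1,\ldots,B_{i-1}$ to the rounds after $B_{i-1}$ are independent
Poisson variables. A round of $B_{m}$ has mean
$\eta\sum_{i'<i}\nu(m-i')\sigma_{i'}$.
\end{quote}
Let $\varphi_i:=\sum_k\nu(k)\sigma_{i-k}$. Run a fed trial in $B_i$ if
$\varphi_i>\frac12$, an unfed trial if $\varphi_i<\frac12$, and decide
by a fair coin if $\varphi_i=\frac12$. In the fed case, the rounds of
$B_i$ receive signals independently, each with probability at least
$\theta$. We obtain the $Z_t$ by thinning, so that $Z_t=1$ only if round
$t$ receives a signal.

Set $\sigma_i:=1$ if the trial succeeds and a further independent coin
shows heads, and $\sigma_i:=0$ otherwise. Choose the bias of this coin
so that $\sigma_i=1$ has probability exactly $1-\varepsilon$ in the fed
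case and exactly $\varepsilon$ in the unfed case. If $\sigma_i=0$, then
$B_i$ sends no signals. If $\sigma_i=1$, use the claim to choose
$M_i\le Y_i-d$ whose conditional law is Poisson$(\eta T)$. The signals
sent from $B_i$ are then the targets of the first $M_i$ of its
messengers still present in $\Sigma_j$ after $B_i$.

There are enough such messengers. Each signal from an earlier block is
an attempt actually made in $\Sigma_j$, and it is not scheduled in the
trial. By Lemma~\ref{comp}, success implies that at most $d$ rounds of
$B_i$ are open in $\Sigma_j$, so at least $Y_i-d$ messengers remain.

The invariant is also preserved. Given $\sigma_1,\ldots,\sigma_{i-1}$,
the pair $(\sigma_i,M_i)$ depends only on the signals received in $B_i$
and on fresh randomness. It is therefore conditionally independent of
the signals already sent to later blocks. The new signals are a Poisson
number of independent targets.

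Thus $(\sigma_i)$ is a Markov chain of finite order, in which
$\sigma_i=1$ has conditional probability $1-\varepsilon$, $\frac12$ or
$\varepsilon$ according as $\varphi_i>\frac12$, $\varphi_i=\frac12$ or
$\varphi_i<\frac12$. The chain is irreducible and aperiodic, and its
rule is unchanged when $0$ and $1$ are exchanged. Hence
$\P(\sigma_i=1)\to\frac12$ as $i\to\infty$. When $\sigma_i=1$, at least
$\delta T$ candidates of age at most $T$ are present at the start of
$B_{i+1}$. This holds for every large $T$, so $r^{(j)}$ saturates by
Lemma~\ref{sat}(ii). This proves \eqref{step}. The last assertion of the
theorem follows as in the proof of Theorem~\ref{main} below.
\end{proof}

\section{Applications}\label{app}

\paragraph{Backoff protocols: proof of Theorem~\ref{main}.}
A candidate who has made $k$ attempts has hazard $p_k$. If
$\inf p_k>0$, then clearly $\kappa=1$. Otherwise there are arbitrarily
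small $p_k$ with $p_k=\min_{i\le k}p_i$. For such a $k$ and
$\gamma\in(0,1)$, put $T:=\lceil\gamma/p_k\rceil$. The hazard is at
least $p_k\ge\gamma/T$ up to and including the $(k+1)$st attempt. This
attempt is scheduled before age $T-1$ with probability at most
$(T-1)p_k\le\gamma$. Hence $\kappa\ge1-\gamma$ for every $\gamma$, and
again $\kappa=1$.

If $\lambda>c$, then Theorem~\ref{spread} and Lemma~\ref{conseq} give
both statements. If $\lambda\le c$, the upper bound is trivial. In that
case, for a nonincreasing game, the throughput is $\lambda$ or $c$ by
Theorem~\ref{gap}, and it cannot exceed $\lambda$. So it equals
$\lambda$.\qed

\medskip
On the collision channel, the number of waiting candidates is therefore
asymptotic to $\lambda t$. This also answers the question in \cite{GL2}
of whether every backoff process is transient.

\paragraph{Instability with full throughput.}
Let $c_n=\frac12$ for $n\ge1$, $\lambda<\frac12$ and $p_k=4^{-k}$. A
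candidate fails $k$ times with probability at least $2^{-k}$, and then
waits $4^k$ rounds on average. The mean waiting time is infinite, so the
process is not positive recurrent. Yet its throughput is $\lambda$ by
Theorem~\ref{main}.

\paragraph{Contention windows.}
Suppose that the first attempt is immediate, and that the wait after the
$k$th attempt is uniform on $\{1,\ldots,w_k\}$, for an arbitrary
sequence $(w_k)$. The hazard during this wait is at least $1/w_k$, and
the argument above gives $\kappa=1$.

The window may instead be chosen at random, as any function of the
candidate's history, provided it is at most $C(a+1)$ at age $a$. Then
$h_a\ge1/(CT)$ for $a<T$, and again $\kappa=1$. The conclusions of
Theorem~\ref{main} hold in both cases.

If the wait is uniform on $\{w_k+1,\ldots,2w_k\}$, then the hazard is at
least $1/w_k$ during more than $w_k/2$ rounds of that wait on average.
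Taking $T=1+2(w_1+\cdots+w_k)$ gives $\kappa\ge\frac14$. So the
throughput is zero whenever $c=0$.

\paragraph{Janken games.}
Let the $n$ participants of a round play a generalized Janken game for
at most $d_n$ throws, and call the round a tie if no leader has emerged.
Then $c_n=\P(X_n\le d_n)$, where $X_n$ is the duration studied in
\cite{FHI}. For a log-game, $X_n$ has mean of order $\log n$ and bounded
variance \cite[Theorem~1]{FHI}, so $c=0$ if $d_n=o(\log n)$. For an
exp-game with index $\rho<1$, the variable $\rho^nX_n$ has an
exponential limit law \cite[Theorem~3]{FHI}, so $c=0$ if
$d_n=o(\rho^{-n})$. Thus ordinary rock-paper-scissors has zero
throughput under every backoff protocol, even if a crowd of $n$ is
allowed $o((3/2)^n)$ throws per round.

\section{Extensions: retry limits and mixed populations}\label{ext}

Practical protocols stop backing off, or give up, after a fixed number
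of failures. With a retry limit the process is positive recurrent, so
instability theorems say nothing about it. The loss of throughput
persists, because it is caused by a finite initial part of the protocol.

\begin{thm}\label{robust}
Consider a protocol, a game and a rate $\lambda$ satisfying the
hypotheses of Theorem~\ref{spread} or Theorem~\ref{age}. For every
$\delta>0$ there is an $\ell$ with the following property. Let the
candidates follow the protocol at ages below $\ell$ and behave
arbitrarily afterwards, and let arbitrary further players take part,
finitely many up to each round. Then the total number of selections
satisfies $\limsup S_t/t\le c+\delta$ almost surely.
\end{thm}
\begin{proof}
Since $R$ saturates, we can choose $\ell$, as in Lemma~\ref{cells}, so
that a cell with thresholds $R_t$ has on average at most $(c+\delta)\ell$
open rounds. Lemma~\ref{comp} holds for each realization, whatever the
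additional attempts are. So every selection occurs in a round that is
open in the cell system. The law of large numbers completes the proof.
\end{proof}

On the collision channel this has two consequences. First, for any fixed
backoff sequence and any $\lambda>0$, the throughput with retry limit
$K$ tends to $0$ as $K\to\infty$. Second, an arbitrarily thin Poisson
stream of backoff users who never give up reduces the total throughput
to zero, even if everyone else runs the tree protocol.

\section{A concluding remark}

Our results do not cover all acknowledgement-based protocols. On the
collision channel, Theorems~\ref{gap} and \ref{spread} show that a
protocol with positive throughput, whose candidates never give up, must
have throughput exactly $\lambda$ and spread zero. Such a protocol would
have to time its late attempts very precisely, or scatter them over many
time scales. Theorem~\ref{age} shows that scattering does not help for
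monotone age-based protocols. With precise timing, however, a gap in one
jam can be copied into the next, and our proofs of \eqref{step} break
down. We conjecture that $R$ saturates for every protocol when
$\lambda>c$.

\end{document}
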